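\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Av}{{\mathbb E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\bx}[1]{[\![#1]\!]}

\begin{document}

\title[Hypergeometric series with multiquadratic parameters]{Integrality of hypergeometric series \\ with multiquadratic parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider a hypergeometric series whose parameters lie in a compositum $K$ of quadratic fields.  We give a finite criterion, necessary and sufficient, for the series to be integral at all large primes in a given residue class.  The proof rests on an equidistribution theorem.  If $1,\alpha_1,\dots,\alpha_s\in K$ are linearly independent over $\Q$, then as $p$ runs over split primes, any fixed number of $p$-adic digits of the $\alpha_i$, divided by $p$, become independent and uniformly distributed.  For the first digit of a single quadratic irrational this is the theorem of Duke, Friedlander, Iwaniec and T\'oth.
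\end{abstract}
\maketitle

\section{Introduction}

For a hypergeometric series with rational parameters, $p$-integrality at large primes depends only on a residue class of $p$, by work of Dwork\cite{Dw} and Christol\cite{C}.  Adolphson-Sperber\cite{AS} treated $A$-hypergeometric series with rational exponents, and showed that failure of integrality at one prime spreads to an arithmetic progression of primes.  These results use the periodicity of the $p$-adic digits of a rational number.  Hong-Wang\cite{HW} asked for an effective criterion when the parameters are algebraic, and found one when they all lie in a single quadratic field.  Franc-Heisz-Nardone\cite{FHN} studied $p$-adic boundedness in that case, partly under a normality hypothesis on the digits.  Here we answer the question of Hong and Wang for every {\it multiquadratic\/} field, that is, every finite compositum of quadratic fields.  This covers all series whose parameters have degree at most two.

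Let $K$ be a multiquadratic field and $S\subseteq K\setminus\{0,-1,-2,\dots\}$ a finite set.  Given integers $w(\gamma)$ for $\gamma\in S$, put
\begin{equation}
F(t)=\sum_{n=0}^\infty F_nt^n,\qquad F_n=\prod_{\gamma\in S}(\gamma)_n^{w(\gamma)},
\end{equation}
where $(\gamma)_n=\gamma(\gamma+1)\cdots(\gamma+n-1)$.  Choose $D\geq 1$ with $K\subseteq\Q(\zeta_D)$ and $DS\subseteq\OO_K$.  Fix $c$ prime to $D$, with inverse $\bar c$ modulo $D$.  Let $K_c$ be the subfield of $K$ fixed by $\zeta_D\mapsto\zeta_D^c$, and put
\[ S_c=S\cap K_c,\qquad w_c=\sum_{\gamma\in S_c}w(\gamma). \]
Let $P_c$ be the set of primes $\pp$ of $K$ lying over rational primes $p\equiv c\pmod D$.  Densities in $P_c$ refer to the ordering by $p$.

For $l\geq 1$ let $T_l$ be the set of homomorphisms $\phi:D^{-1}\OO_{K_c}\to\R/\Z$ with $\phi(1/D)=\bar c^{\,l}/D$.  It is a coset of a torus of dimension $[K_c:\Q]-1$.  Call $\phi$ {\it generic\/} if $\phi(\gamma)\neq\phi(\gamma')$ whenever $\gamma,\gamma'\in S_c\cup\{1\}$ and $\gamma-\gamma'\notin\Z$.  The generic points form an open set of full measure.  Write $\langle\cdot\rangle$ for the representative in $(0,1]$.  For $\gamma\in S_c$ define
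\begin{equation}\label{defh}
h(\phi,\gamma)=\sum_{\gamma'}w(\gamma'),\qquad h_l(\gamma)=\min\{h(\phi,\gamma)\mid \text{$\phi\in T_l$ generic}\},
\end{equation}
where the sum is over those $\gamma'\in S_c$ for which $\langle\phi(\gamma')\rangle<\langle\phi(\gamma)\rangle$ or $\gamma'-\gamma\in\{0,1,2,\dots\}$.  Call $\gamma$ {\it terminal\/} if none of $\gamma-1,\gamma-2,\dots$ lies in $S_c$.

\begin{theorem}\label{main}
The series $F(t)$ has $\pp$-integral coefficients for all but finitely many $\pp\in P_c$ if and only if one of the following holds.

{\rm (a)} $w_c>0$ and $h_1(\gamma)\geq 0$ for all $\gamma\in S_c$.

{\rm (b)} $w_c=0$ and, for every $l\geq 1$, one has $h_l(\gamma)\geq 0$ for all terminal $\gamma\in S_c$ and $h_1(\gamma)+\dots+h_l(\gamma)\geq 0$ for all $\gamma\in S_c$.

If neither holds, integrality fails on a subset of $P_c$ of positive lower density.  If $w_c<0$, or if $w_c=0$ and $h_l(\gamma)<0$ for some $l$ and some terminal $\gamma$, then for every $B$ the set of $\pp\in P_c$ with $\inf_n{\rm ord}_\pp\:F_n<-B$ has density one.
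\end{theorem}

The criterion is finite.  Only $l$ up to the order of $c$ modulo $D$ need be considered, and $h(\phi,\gamma)$ is constant on the cells of an explicit rational polyhedral decomposition of $T_l$.  By \cite[Theorem 1.3]{HW}, checking all $c$ decides whether $F(bt)\in\OO_K[[t]]$ for some $b\neq 0$.

Suppose that $w_c=0$ and that no numerator parameter differs from a denominator parameter by an integer.  Then the second condition in (b) follows from the first, and we obtain a dichotomy analogous to that of \cite[Section 7]{AS}: the primes of integrality are either cofinite in $P_c$ or of density zero.

{\bf Example.}  Take $D=24$ and
\[ F_n=\frac{(\sqrt2)_n(\sqrt3)_n(-\sqrt2-\sqrt3)_n}{(2/3)_n\,n!^2}. \]
Three numbers in $(0,1)$ with integral sum cannot all exceed $2/3$, but they can all exceed $1/3$.  So $F(t)$ is integral at all large primes of $P_1$, and only at a set of density zero in $P_{-1}$.

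Theorem~\ref{main} is deduced from the next result, whose proof takes up most of the paper.  For $t\in\Q_p$ let $\{t\}_p\in\Z[1/p]\cap[0,1)$ be its fractional part.  A split prime $\pp$ embeds $K$ in $\Q_p$, and we then write $\{t\}_\pp$ for $t\in K$.  If $\alpha=a_0+a_1p+\cdots$ under this embedding, then $\{\alpha/p^l\}_\pp=a_{l-1}/p+O(1/p)$.

\begin{theorem}\label{digits}
Let $K$ be multiquadratic, and let $c\bmod D$ be a reduced residue class whose primes split completely in $K$.  Let $1,\alpha_1,\dots,\alpha_s\in K$ be linearly independent over $\Q$ and let $L\geq 1$.  As $\pp$ runs over $P_c$, the points
\[ \big(\{\alpha_i/p^l\}_\pp\big)_{1\leq i\leq s,\ 1\leq l\leq L} \]
are equidistributed in $(\R/\Z)^{sL}$.
\end{theorem}

For $K$ quadratic and $L=1$ this is due to Duke-Friedlander-Iwaniec\cite{DFI} and T\'oth\cite{T}, and it is the analytic input of \cite{HW}.  Theorem~\ref{digits} applies also to polynomials of arbitrarily large degree.  For instance, it shows that the roots of $t^4+1$, or of the minimal polynomial of $\sqrt2+\sqrt3+\sqrt5$, are equidistributed to the moduli $p^l$ for each fixed $l$.  In degree greater than two, the published equidistribution results known to us concern averages over composite moduli (Hooley\cite{H}, Zehavi\cite{Z}, Kowalski-Soundararajan\cite{KS}).  The higher digits are needed for part (b) of Theorem~\ref{main}.

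The proof uses no automorphic forms.  Along a line in $\OO_K$ or $\OO_K^2$, the phase in the relevant Weyl sum is essentially periodic modulo a power of a discriminant (Section~5).  When that discriminant is smooth, the $q$-analogue of van der Corput's method gives cancellation.  This combination comes from Heath-Brown's work\cite{HB} on prime factors of $n^3+2$; see also Graham-Ringrose\cite{GR}, and Dartyge\cite{Da} and de la Bret\`eche\cite{dlB} for biquadratic fields.  The additional step is to show that almost every point lies on such a line in one of boundedly many directions (Section~6).  For this we show that smooth numbers are uniform in prescribed directions (Section~4), using theorems of Sun\cite{S} and Tao-Ziegler\cite{TZ}.  Concatenation theorems were applied earlier to sieve problems in number fields by Green-Sawhney\cite{GS}.

We do not settle the question of Hong and Wang for arbitrary number fields.  The obstacle is described at the end of Section~7.

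\section{Proof of Theorem \ref{main}}

In this section we assume Theorem~\ref{digits}.  Let $\pp\in P_c$ with $p$ large.  If $\gamma\in S\setminus S_c$, then $\gamma$ is not congruent modulo $\pp$ to its image under Frobenius, so $(\gamma)_n$ is a $\pp$-unit.  If $\gamma\in S_c$, then $\gamma\in\Z_p$.  Let $r_l(\gamma)$ and $n_l$ be the least nonnegative residues of $-\gamma$ and $n$ modulo $p^l$.  Counting multiples of $p^l$ gives
\begin{equation}\label{val}
{\rm ord}_\pp\:F_n=w_c\sum_{l\geq1}\lfloor n/p^l\rfloor+\sum_{l\geq1}H_l(n),\qquad H_l(n)=\sum_{r_l(\gamma)<n_l}w(\gamma).
\end{equation}

Put $\tau={\rm Tr}_{K/\Q}/[K:\Q]$ and $\phi_l(\gamma)=\tau(\gamma)/p^l-\{\gamma/p^l\}_\pp$.  Then $\phi_l\in T_l$.  A fixed nonzero element of $K$ is a $\pp$-unit for large $p$.  Hence for any constant $C$, all large $p$ and all $l$, the following hold for $\gamma,\gamma'\in S_c$:
\begin{itemize}
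\item $r_l(\gamma)>C$;
\item $p^l-r_l(\gamma)>C$, unless $\gamma\in\Z$, in which case $p^l-r_l(\gamma)=\gamma$;
\item $|r_l(\gamma)-r_l(\gamma')|>C$, unless $\gamma-\gamma'\in\Z$, in which case $r_l(\gamma)-r_l(\gamma')=\gamma'-\gamma$.
\end{itemize}
It follows that $\langle\phi_l(\gamma)\rangle=(r_l(\gamma)+\tau(\gamma))/p^l$, that $\phi_l$ is generic, and that the sum \eqref{defh} for $\phi_l$ runs over the $\gamma'$ with $r_l(\gamma')\leq r_l(\gamma)$.  So either $H_l(n)$ is an empty sum or
\begin{equation}\label{Hh}
H_l(n)=h(\phi_l,\gamma_l),
\end{equation}
where $\gamma_l$ is the parameter with the largest $r_l(\gamma_l)<n_l$.

\begin{lemma}\label{nearzero}
Suppose $h_1(\gamma)\geq 0$ for all $\gamma\in S_c$.  There is $\epsilon>0$ such that $h(\phi,\gamma)\geq 0$ whenever $l\geq1$, $\phi\in T_l$ is generic and $\langle\phi(\gamma)\rangle<\epsilon$.
\end{lemma}

\begin{proof}
There are only finitely many distinct $T_l$.  If the lemma fails, there are therefore $l$, $\gamma$ and generic points $\phi+v_k\to\phi$ in $T_l$ with $\langle(\phi+v_k)(\gamma)\rangle\to0$ and $h(\phi+v_k,\gamma)<0$.  Choose a prime $u\equiv c^{l-1}\pmod D$ so large that $\phi$ and $u\phi$ vanish on the same elements of $S_c$.  Then $u\phi+v_k\in T_1$.  For large $k$ only those elements contribute to $h(\phi+v_k,\gamma)$ or to $h(u\phi+v_k,\gamma)$, so the two values agree.  The second is unchanged by a small perturbation of $u\phi+v_k$ to a generic point.  Thus $h_1(\gamma)<0$, a contradiction.
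\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (a), so that $H_1(n)\geq 0$.  If some $H_l(n)$ is negative, take the largest such $l$; then $l\geq2$.  By \eqref{Hh} and Lemma~\ref{nearzero}, $n\gg p^l$.  The first sum in \eqref{val} is then $\gg p^{l-1}$ and the second is $\geq-O(l)$, so $F_n$ is $\pp$-integral for large $p$.

Assume (b).  Suppose $\gamma=\gamma_l$ is not terminal, and let $j\geq1$ be least with $\gamma-j\in S_c$.  Then $n_l=r_l(\gamma)+i$ with $1\leq i\leq j$.  The same equation holds at every lower level, so $\gamma_1=\dots=\gamma_l$.  Take the largest such $l$, or $l=0$ if there is none.  The levels up to $l$ contribute at least $h_1(\gamma)+\dots+h_l(\gamma)\geq0$ to \eqref{val}, and each higher level contributes a nonnegative amount.  This proves sufficiency.

Next let $w_c<0$ and $n=p^k$.  If $H_l(n)\neq0$, then $p^l$ divides the norm of some $D(\gamma+i)$ with $0\leq i<n$, so $l\ll k$.  Hence ${\rm ord}_\pp\:F_n\leq-p^{k-1}+O(k)$, which tends to $-\infty$ with $k$.

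For the remaining cases apply Theorem~\ref{digits} to $K_c$ and a basis $1/D,\alpha_1,\dots,\alpha_s$ of $D^{-1}\OO_{K_c}$.  It shows that $(\phi_1,\dots,\phi_L)$ is equidistributed in $T_1\times\dots\times T_L$ for every $L$.  Call $\pp$ {\it $L$-typical\/} if, for all $l\leq L+1$, the numbers $r_l(\gamma)$ and the numbers $|r_l(\gamma)-r_l(\gamma')|$ with $\gamma-\gamma'\notin\Z$ exceed $3p^{l-1}$.  These primes have density one.  For them $H_l(n)=0$ whenever $n\leq p^L$ and $l>L$.

Let $w_c>0$ and $h_1(\gamma)<0$.  A positive proportion of the $\pp$ are $1$-typical with $h(\phi_1,\gamma)<0$.  Since $h(\phi_1,\gamma)\neq w_c$, the number $r_1(\gamma)$ is not the largest value of $r_1$.  So $n=r_1(\gamma)+1$ is less than $p$, and ${\rm ord}_\pp\:F_n=h(\phi_1,\gamma)<0$.

Let $w_c=0$ and $h_1(\gamma)+\dots+h_L(\gamma)<0$.  A positive proportion of the $\pp$ are $L$-typical with $h(\phi_l,\gamma)=h_l(\gamma)$ for all $l\leq L$.  For $n=r_L(\gamma)+1$ we have $H_l(n)=h_l(\gamma)$ for $l\leq L$, both sides being zero if $n_l=0$.  So ${\rm ord}_\pp\:F_n<0$.

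Finally let $w_c=0$ and $h_{l_0}(\gamma)<0$ with $\gamma$ terminal.  For $L$-typical $\pp$ choose $n=\sum_{l\leq L}d_lp^{l-1}$ as follows.  If $h(\phi_l,\gamma)<0$, choose the digit $d_l$ so that $[d_lp^{l-1},(d_l+1)p^{l-1}]$ lies strictly between $r_l(\gamma)$ and the next larger value of $r_l$.  Then $H_l(n)\leq-1$.  Otherwise take $d_l=0$, so that $H_l(n)=0$.  This gives
\[ \inf_n{\rm ord}_\pp\:F_n\leq-\#\{l\leq L\mid h(\phi_l,\gamma)<0\}. \]
For $l\equiv l_0$ modulo the order of $c$, the events $h(\phi_l,\gamma)<0$ are asymptotically independent and have the same positive probability.  Letting $L\to\infty$ proves the last assertion.
\end{proof}

\section{Elementary estimates}

From now on $x\to\infty$.  Objects may depend on $x$ unless they are called fixed, and implied constants may depend on fixed objects.  We write $\Av$ for an average, $e(t)=e^{2\pi it}$, and $v[H]=\{hv\mid h\in\Z,\ |h|\leq H\}$.

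Let $f$ be a function on an abelian group and let $Q_1,\dots,Q_s$ be finite nonempty multisets in that group.  With $\mathcal C$ denoting complex conjugation, put
\[ \bx{f}(\xi)=\Av_{h^0,h^1\in Q_1\times\dots\times Q_s}\prod_{\omega\in\{0,1\}^s}{\mathcal C}^{|\omega|}f(\xi+h_1^{\omega_1}+\dots+h_s^{\omega_s}). \]
This is the $2^s$-th power of the box norm of $h\mapsto f(\xi+\sum h_j)$, so it is nonnegative.

\begin{lemma}\label{CS}
Let $\xi$ be a random group element whose law changes by at most $\epsilon$ in $\ell^1$ under translation by any element of $Q_1+\dots+Q_s$.  Let $f,f_1,\dots,f_s$ be bounded by $1$, with $f_j$ invariant under translation by $Q_j$.  Then
\[ |\Av\,f(\xi)f_1(\xi)\cdots f_s(\xi)|\leq\epsilon+\big(\Av\,\bx{f}(\xi)\big)^{1/2^s}. \]
\end{lemma}

\begin{proof}
Replace $\xi$ by $\xi+\sum h_j$ and average over $h_j\in Q_j$.  The factor $f_j$ does not depend on $h_j$.  For each $\xi$, $s$ applications of the Cauchy-Schwarz inequality therefore bound the average over $h$ by $\bx{f}(\xi)^{1/2^s}$ (see \cite[Appendix B]{GT}).  Now use H\"older's inequality.
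\end{proof}

\begin{lemma}\label{vdC}
Let $\ell$ be prime, $a\geq1$ and $\ell^a\leq T^{1/3}$.  Let $P\in\Z[k]$ be nonzero modulo $\ell$, and let $U\in\Z_{(\ell)}[k,1/P]$ reduce modulo $\ell$ to $b/(k-b')$ with $b\neq0$.  Put $f(k)=e(\{U(k)/\ell^a\}_\ell)$ if $\ell\nmid P(k)$, and $f(k)=0$ otherwise.  Let $f_1,\dots,f_s$ be bounded by $1$ and have periods $q_j\leq T^{1/3}$ prime to $\ell$.  Then
\[ \Av_{|k|\leq T}\,f(k)f_1(k)\cdots f_s(k)\ll_{s,\deg P}\ell^{-1/2^{s+2}}. \]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{CS} with $Q_j=q_j[T^{1/3}]$.  If $a\geq2$, include also $Q_0=\ell^{a-1}[T^{1/3}]$ and use
\[ U(k+\ell^{a-1}h)\equiv U(k)+\ell^{a-1}hU'(k)\pmod{\ell^a}. \]
Outside $O(1)$ classes of $k$ modulo $\ell$, the product in $\bx{f}(k)$ equals $e(V(k)/\ell)$.  Here $V(k)=\sum_\omega\pm U(k+t_\omega)$ if $a=1$, and $V(k)=(h-h')\sum_\omega\pm U'(k+t_\omega)$ if $a\geq2$, where the $2^s$ shifts $t_\omega$ come from $Q_1,\dots,Q_s$.  Outside a proportion $O(1/\ell)$ of the choices, the $t_\omega$ are distinct modulo $\ell$ and $h\not\equiv h'$.  Then $V$ modulo $\ell$ is a nonconstant rational function of bounded degree, and Weil's bound shows that the average over $k$ is $O(\ell^{-1/2})$.
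\end{proof}

\section{Uniformity of smooth numbers}

Let $M$ be a fixed number field of degree $n$ with a fixed integral basis.  Let $B(Z)$ be the set of elements of $\OO_M$ with coordinates in $[-Z,Z]$.  Suppose $\log y\asymp\log Z\asymp\log x$.  Call $\xi\in\OO_M$ {\it smooth\/} if it is nonzero and all its prime ideal factors have norm at most $y$.  Let $\rho$ be the value of Dickman's function at $n\log Z/\log y$.  Then $\rho\gg1$, and $\rho$ changes by $o(1)$ if $Z$ is multiplied by a fixed constant.  Put
\[ f=1_{\rm smooth}-\rho,\qquad g_Z=f\cdot1_{B(Z)},\qquad \|g_Z\|^{2^s}_{Q_1,\dots,Q_s}=Z^{-n}\sum_\xi\bx{g_Z}(\xi). \]
In this section $s\geq2$ is fixed.

\begin{lemma}\label{gowers}
If $Q_j=q_jB(\kappa_jZ)\subseteq B(Z)$ with fixed positive integers $q_j$ and fixed $\kappa_j>0$, then $\|g_Z\|_{Q_1,\dots,Q_s}=o(1)$.
\end{lemma}

\begin{proof}
We first show that the sum of $g_Z$ over the part of any box lying in a residue class to a fixed modulus is $o(Z^n)$.  For $\xi\neq0$ we have $1_{\rm smooth}(\xi)=\sum_{\fd\mid\xi}\mu(\fd)$, where $\fd$ runs over products of primes of norm greater than $y$.  All successive minima of $\fd$ are $\asymp(N\fd)^{1/n}$.  So for $N\fd\leq Z^{n-\epsilon}$ the multiples of $\fd$ are counted by their density $1/N\fd$, with error $O(Z^{n-\epsilon/n}/N\fd)$.  A larger $\fd$ has $O(Z^n/N\fd)$ nonzero multiples in $B(Z)$, and none unless $N\fd\ll Z^n$.  By Mertens' theorem the larger $\fd$ contribute $O(\epsilon Z^n)$, while $\sum_{N\fd\leq Z^n}1/N\fd\ll1$ and $\sum_{N\fd\leq Z^n}\mu(\fd)/N\fd=\rho+o(1)$.  The claim follows.

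We now use Sun's extension \cite[Theorem 1.10]{S} of the structure theorem of Frantzikinakis-Host\cite{FH}.  Let $\tilde N$ be the least prime exceeding a fixed multiple of $N$.  The theorem says that for each $\epsilon>0$ there are $q$ and $R$ with the following property.  For large $N$, uniformly in multiplicative functions $\chi$ on $\OO_M$ with $|\chi|\leq1$, one can write $\chi1_{\{1,\dots,N\}^n}=\chi_1+\chi_2$ on $(\Z/\tilde N\Z)^n$, where $|\chi_1(\xi+qe_i)-\chi_1(\xi)|\leq R/N$ for each basis vector $e_i$, and $\|\chi_2\|_{U^s}\leq\epsilon$.

Take $\chi=1_{\rm smooth}$, $N=\lfloor Z\rfloor$ and $g=f1_{\{1,\dots,N\}^n}$.  Let $g'$ be the average of the translates of $g$ by $qB(\epsilon N/(qR))$.  The decomposition gives $\|g-g'\|_{U^s}\ll\epsilon^{1/2^s}$, and $g'=o(1)$ uniformly by the first paragraph.  Hence $\|g\|_{U^s}=o(1)$.  Changing signs in the basis and adding gives $\|g_Z\|_{U^s}=o(1)$.  Finally, each $Q_j$ has density $\gg1$ in $(\Z/\tilde N\Z)^n$, and multiplication by $\prod_j1_{Q_j}(h_j)$ does not increase a box norm in $s\geq2$ variables.
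\end{proof}

For $Q=v[H]$ write $\delta Q=v[\delta H]$.  Call a family $\mathcal Q$ of progressions, each depending on $x$, {\it negligible\/} if every norm of $g_Z$ along a fixed list of at least two of its members is $o(1)$.  Lemma~\ref{gowers} provides such a family.

\begin{lemma}\label{concat}
Given $s$, a power $S$ of $2$, and $\epsilon>0$, there is $I_0$ with the following property.  Let $I\geq I_0$ be fixed, let $\mathcal Q$ be negligible, and let $Q_{ij}\subseteq B(Z)$, for $i\leq I$ and $j\leq s$, have the form $v[H]$.  Suppose that
\begin{equation}\label{sumset}
\delta Q_{i_1j_1}+\dots+\delta Q_{i_Sj_S}
\end{equation}
contains a member of $\mathcal Q$ whenever $\delta>0$ is fixed and $i_1,\dots,i_S$ are distinct.  Then $\Av_{i\leq I}\|g_Z\|_{Q_{i1},\dots,Q_{is}}\leq\epsilon$ for large $x$.
\end{lemma}

\begin{proof}
The Bessel inequality of Tao-Ziegler\cite[Theorem 1.24]{TZ} concerns progressions $Q_{ij}$ of bounded rank and a function bounded by $1$.  It says that if the mean over $i,i'$ of the norm along the $s^2$ progressions $\delta Q_{ij}+\delta Q_{i'j'}$ is at most $\delta$, then the mean over $i$ of the norm along $Q_{i1},\dots,Q_{is}$ is at most $c(\delta)$.  The function $c$ depends only on $s$ and the rank, and $c(\delta)\to0$ as $\delta\to0$.

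Apply this $\log_2S$ times, on a torus of side $O_{s,S}(Z)$.  It then suffices to show that the mean over $(i_1,\dots,i_S)$ of the norm along the sums \eqref{sumset} is at most $\delta_1$, where $\delta,\delta_1>0$ depend only on $s$, $S$, $\epsilon$ and $n$.  Tuples with a repeated index contribute $O(S^2/I)$.

For the other tuples we use a monotonicity property.  Replacing one progression $Q$ by a nonempty subset $Q'$ of its $\delta'$-dilate lowers the defining power of the norm by at most $O(\delta')$.  Indeed, that power is an average of quantities $Z^{-n}\|\mu_Q*g\|_2^2$, where $\mu_Q$ is the uniform measure on $Q$ and $g$ is bounded with support of size $O(Z^n)$, and $\|\mu_Q-\mu_Q*\mu_{Q'}\|_1\ll\delta'$.  By hypothesis we may take every $Q'$ in $\mathcal Q$, with $\delta'$ arbitrarily small.  So these norms are $o(1)$.
\end{proof}

\begin{proposition}\label{direc}
For fixed nonzero $v_1,\dots,v_s\in\OO_M$ and fixed $\kappa_j>0$,
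\[ \|g_Z\|_{v_1[\kappa_1Z],\dots,v_s[\kappa_sZ]}=o(1). \]
\end{proposition}

\begin{proof}
Suppose not.  Along a subsequence we have
\[ \sum_{\xi\in B(Z)}f(\xi)W(\xi)\gg Z^n,\qquad W(\xi)=\Av_h\prod_{\omega\neq0}g_Z\Big(\xi+\sum_j\omega_jh_jv_j\Big), \]
where $h_j$ is the difference of two independent uniform integers in $[-\kappa_jZ,\kappa_jZ]$.

We begin as in K\'atai\cite{Ka} and Bourgain-Sarnak-Ziegler\cite{BSZ}.  Fix $R_0$ and a much larger $R_1$, both powers of $2$.  For each principal prime ideal with norm in $(R_0,R_1]$ choose a generator $\pi$ whose conjugates are all $\asymp|N\pi|^{1/n}$.  Put $A=\sum1/|N\pi|$, which is large.  The number of these $\pi$ dividing $\xi\in B(Z)$ has mean $A+o(1)$ and variance $O(A)$, so
\[ \sum_\pi\ \sum_{\pi\eta\in B(Z)}f(\pi\eta)W(\pi\eta)\gg AZ^n. \]
Each inner sum is $O(Z^n/|N\pi|)$, and $f(\pi\eta)=f(\eta)$.  By the prime ideal theorem there is thus an $R\geq R_0$ such that $\gg R/\log R$ of the $\pi$ with $R<|N\pi|\leq2R$ satisfy
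\begin{equation}\label{corr}
\Av_{\eta:\,\pi\eta\in B(Z)}\,f(\eta)W(\pi\eta)\gg1.
\end{equation}
The implied constants do not depend on $R_0$.  Passing to a subsequence, we may assume that $R$ and these $\pi$ are fixed.

Put $\pi^*=N\pi/\pi$.  A factor of $W(\pi\eta)$ with $\omega_j=1$ is invariant under $(\eta,h_j)\mapsto(\eta+\pi^*v_j,h_j-N\pi)$.  The $\eta$ in \eqref{corr} form a positive proportion of $B(Z')$ for a suitable $Z'\asymp ZR^{-1/n}$.  Lemma~\ref{CS}, applied to the pair $(\eta,h)$, gives
\begin{equation}\label{large}
\|g_{Z'}\|_{\pi^*v_1[\kappa Z'],\dots,\pi^*v_s[\kappa Z']}\gg1
\end{equation}
for a small fixed $\kappa$.  Here $\kappa$ depends on $R$, but the implied constant does not.

A rational hyperplane contains $\pi^*$ for only $O(R^{1-1/n})$ of the $\pi$, since the condition is a nontrivial polynomial equation of degree $n-1$ in $\pi$.  Given $I$, and $R_0$ large enough, we can therefore choose $I$ of the $\pi$ in turn so that any $n$ of the $\pi^*$ are linearly independent.  Take $S\geq sn$.  In each sum \eqref{sumset} formed from the progressions in \eqref{large}, some $n$ terms have the same $j$.  So the sum contains $qB(\kappa'Z')$ for some fixed $q$ and $\kappa'$.  For large $I$, Lemmas~\ref{gowers} and~\ref{concat} now contradict \eqref{large}.
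\end{proof}

The next result allows us to handle two variables of different sizes.

\begin{proposition}\label{dilate}
Let $K$ be a fixed number field.  Suppose $\log X\asymp\log Y\asymp\log x$, $y\leq Y$ and $X/Y\to\infty$.  There is an integer $m\asymp X/Y$ with these properties.

{\rm (a)} Every prime power dividing $m$ is at most $y$, and $\sum_{\ell\mid m}\ell^{-1/2}\ll1$, the sum being over primes.

{\rm (b)} For every subfield $M$ of $K$, all fixed $C,\kappa>0$ and all fixed nonzero $v_1,\dots,v_s\in\OO_M$, one has $\|g_{CX}\|_{mv_1[\kappa Y],\dots,mv_s[\kappa Y]}=o(1)$.
\end{proposition}

\begin{proof}
Fix an integer $a$ with $N_0=(X/Y)^{1/a}\leq y^{1/2}$.  For a fixed $I$ and an integer $N\in[N_0,2N_0]$, put
\[ m_i=(N+i+1)\cdots(N+i+a),\qquad 1\leq i\leq I. \]
For large $x$ we have $X/Y\leq m_i\leq3^aX/Y$, and the prime powers dividing $m_i$ are at most $3a!N_0\leq y$.  By averaging we can choose $N$ so that $\Av_i\sum_{\ell\mid m_i}\ell^{-1/2}\ll_a1$.  Then at least half of the $m_i$ satisfy (a), with a constant independent of $I$.

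Any $a+1$ distinct translates of a polynomial of degree $a$ are linearly independent, by Taylor's formula and Vandermonde's determinant.  So for some fixed $q\geq1$, each of $q,qN,\dots,qN^a$ is a combination of any $a+1$ of the $m_i$ with fixed integer coefficients.  Since $N=o(Y)$, expansion in base $N$ shows that the sum of $a+1$ progressions $m_iv[\delta Y]$ with distinct $i$ contains $qv[\delta'X]$ for some fixed $\delta'>0$.

Apply Lemma~\ref{concat} with $S\geq s(a+1)$ and the negligible family of Proposition~\ref{direc}.  For small $\kappa$ it shows that the mean over $i$ of the norm in (b) is arbitrarily small once $I$ is large.  Hence any finite list of these norms can be made arbitrarily small by one $m_i$ satisfying (a).  It is enough to consider rational $C$, by continuity, and small rational $\kappa$, by the monotonicity in the proof of Lemma~\ref{concat}.  A diagonal argument over these countably many norms gives $m$.
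\end{proof}

\section{The Weyl sum along a line}

Let $K$ be multiquadratic of degree $d\geq2$, with group $G$ and ring of integers $\OO$.  Changing notation, fix $\alpha_1,\dots,\alpha_L\in K$ with $\alpha_L\notin\Q$, and fix $\sigma_0\in G$ with $\sigma_0\alpha_L\neq\alpha_L$.  Call a nonzero ideal $\fa$ {\it primitive\/} if it is prime to the denominators of the $\alpha_l$ and its distinct prime factors lie over distinct completely split rational primes.  In that case there are $\nu_l\in\Z$ with $\alpha_l\equiv\nu_l\pmod{\fa^l}$, and we put
\begin{equation}\label{defE}
E(\fa)=e\bigg(\sum_{l=1}^L\frac{\nu_l}{(N\fa)^l}\bigg).
\end{equation}
For other ideals put $E(\fa)=0$.  By Weyl's criterion, Theorem~\ref{digits} follows if we show that for all such data and every fixed Dirichlet character $\chi$ modulo $D$,
\begin{equation}\label{goal}
\sum_{N\pp\leq x}\chi(N\pp)E(\pp)=o(x/\log x).
\end{equation}

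Let $r=1$ or $2$, fix nonzero ideals $\fc_1,\dots,\fc_r$, and put $\Lambda=\fc_1\times\dots\times\fc_r$.  For $\xi\in\Lambda$ put
\[ \fa(\xi)=\prod_i\xi_i\fc_i^{-1},\qquad n(\xi)=\prod_iN\xi_i/N\fc_i. \]
Then $n$ is a polynomial on $\Lambda$ with integer coefficients.  Define $E(\xi)$ as $E(\fa(\xi))$, but with the signed integer $n(\xi)$ in place of $N\fa$ in \eqref{defE}.  Fix a positive integer $c_0$ divisible by the $N\fc_i$, with all $c_0\alpha_l\in\OO$.

Let $v\in(c_0\OO)^r$ have nonzero coordinates.  The roots of the polynomial $P(k)=n(\xi+kv)$ are the numbers $\beta_{i\sigma}=-\sigma(\xi_i/v_i)$.  The integer
\[ \Delta_v(\xi)=\prod_iNv_i\prod_{(i,\sigma)\neq(j,\tau)}\big(\sigma(\xi_i)\tau(v_j)-\tau(\xi_j)\sigma(v_i)\big) \]
is invariant under $\xi\mapsto\xi+v$, as are the differences of the roots.  Suppose $\Delta=\Delta_v(\xi)\neq0$.  Define
\[ R_\xi(k)=\sum_{i,\sigma}\bigg(\text{principal part at $k=\beta_{i\sigma}$ of }\ \sum_{l=1}^L\frac{\sigma\alpha_l}{P(k)^l}\bigg). \]
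This function is invariant under $G$, so it lies in $\Q(k)$, and $R_{\xi+v}(k)=R_\xi(k+1)$.  The coefficients of the principal parts are fixed integer polynomials in the $\sigma\alpha_l$, in $1/n(v)$ and in the reciprocals of the differences of the roots.  Hence $\Delta^{C_0}P^LR_\xi\in\Z[k]$ for some $C_0=C_0(d,L)$.

For a prime $\ell\mid\Delta$ put $\psi_\ell(\xi)=e(-\{R_\xi(0)\}_\ell)$ if $\ell\nmid n(\xi)$, and $\psi_\ell(\xi)=0$ otherwise.  Put $\Psi_v=\prod_{\ell\mid\Delta}\psi_\ell$.  By what was just said,
\begin{equation}\label{period}
\text{$k\mapsto\psi_\ell(\xi+kv)$ has period $\ell^{C_0\,{\rm ord}_\ell\,\Delta}$.}
\end{equation}

\begin{lemma}\label{recip}
If $n(\xi)$ is nonzero and prime to $\Delta$, then $E(\xi)=e(R_\xi(0))\Psi_v(\xi)$.
\end{lemma}

\begin{proof}
Let $\ell\mid n(\xi)$ and let $\lambda$ be a prime of $K$ over $\ell$.  The roots are $\lambda$-integral and distinct modulo $\lambda$, so exactly one of them is divisible by $\lambda$.  Replacing $\lambda$ by a conjugate, we may assume it is $\beta_{i1}$.  Then $\sigma\lambda\mid\fa(\xi)$ only for $\sigma=1$.  This shows that $\fa(\xi)$ is primitive.

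The function $R_\xi-\sum_l\alpha_l/P^l$ is a sum of principal parts at the other roots, with $\lambda$-integral coefficients.  So its value at $0$ is $\lambda$-integral.  With $t=\sum_l\nu_l/n(\xi)^l$ we get $\{R_\xi(0)\}_\ell=\{t\}_\ell$.  For $\ell\nmid n(\xi)\Delta$ both of these fractional parts vanish, and for $\ell\mid\Delta$ we have $\{t\}_\ell=0$.  The lemma follows because every rational number is congruent modulo $1$ to the sum of its $\ell$-adic fractional parts.
\end{proof}

Put $y_0=\exp(\sqrt{\log x})$.  Call a prime $\ell>y_0$ {\it simple\/} for $(\xi,v)$ if $\ell\nmid n(v)$ and there is a $\lambda\mid\ell$ such that $\beta_{11}-\beta_{r\sigma_0}$ has order one at $\lambda$, while the difference of every other unordered pair of roots is a $\lambda$-unit.

\begin{lemma}\label{simple}
If $x$ is large and $\ell$ is simple, then $\ell^{2L-1}R_\xi$ lies in $\Z_{(\ell)}[k,1/P]$ and reduces modulo $\ell$ to $b/(k-b')$ with $b\neq0$.
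\end{lemma}

\begin{proof}
Put $t=k-\beta_{11}$ and $\epsilon=\beta_{11}-\beta_{r\sigma_0}$.  Then $P=t(t+\epsilon)P_1$, where $P_1(\beta_{11})$ is a $\lambda$-unit.  Subtract $\sum_l\sigma_0\alpha_l/P^l$ from $R_\xi$.  This removes the pole at $\beta_{r\sigma_0}$, and the principal parts at the roots of $P_1$ are $\lambda$-integral.  So modulo $\OO_\lambda[k,1/P]$, the function $R_\xi$ equals the principal part at $t=0$ of
\[ \sum_{l=1}^L(\alpha_l-\sigma_0\alpha_l)\,t^{-l}(t+\epsilon)^{-l}P_1^{-l}. \]
Expand in powers of $t$.  The term
\[ (\alpha_L-\sigma_0\alpha_L)\binom{-L}{L-1}P_1(\beta_{11})^{-L}\epsilon^{1-2L}\,t^{-1} \]
has coefficient of order $1-2L$ at $\lambda$, since $\ell$ is large.  All other terms of the principal part have larger order.  As $\ell$ is unramified and $R_\xi\in\Q(k)$, the lemma follows.
\end{proof}

\section{Covering by lines with smooth discriminant}

Let $\log X\asymp\log Y\asymp\log x$.  Put $T=Y^{1/4}$ and $y=Y^{\kappa_0}$, where $\kappa_0>0$ is small in terms of $d$ and $L$ only.  If $r=1$ we take $X=Y$ and $m=1$.  If $r=2$ we assume $X/Y\to\infty$ and take $m$ from Proposition~\ref{dilate}.  Let $\Omega$ be the set of $\xi\in\Lambda$ with $\xi_1\in B(X)$ and, if $r=2$, $\xi_2\in B(Y)$.  Probabilities refer to the uniform measure on $\Omega$.

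Fix $\theta\in\OO$ generating $K$ and put $\delta_j=c_0(\theta+j)$ for $j\geq1$.  For $i\neq j$ the ratio $\delta_i/\delta_j$ also generates $K$.  Our directions are
\[ v^{(j)}=\delta_j\quad(r=1),\qquad v^{(j)}=(m\delta_j,\,j\delta_j)\quad(r=2). \]
Every $\sigma\neq1$ has order two, so we can fix a nonzero $\theta_\sigma\in\OO$ with $\sigma\theta_\sigma=-\theta_\sigma$.  Let $\Phi_j$ consist of the $\Q$-linear maps
\begin{align}
\xi&\mapsto\theta_\sigma\big(\xi_i\,\sigma\delta_j-\delta_j\,\sigma\xi_i\big)\in K^\sigma &&(i\leq r,\ \sigma\neq1),\label{formP}\\
\xi&\mapsto j\,\xi_1\,\sigma\delta_j-m\,\delta_j\,\sigma\xi_2\in K &&(\sigma\in G,\ \text{only if $r=2$}).\label{formL}
\end{align}
They vanish at $v^{(j)}$.  The integer $\Delta_{v^{(j)}}(\xi)$ divides a fixed multiple of $\big(m\prod_{\varphi\in\Phi_j}N\varphi(\xi)\big)^{O_d(1)}$.

Each $\varphi\in\Phi_j$ is surjective onto the indicated field $M$, already as a function of one variable and with fixed coefficients.  Hence
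\begin{equation}\label{law}
\text{$\varphi(\xi)\in B(O(Z))$, and each value has probability $O(Z^{-[M:\Q]})$,}
\end{equation}
where $Z=Y$ for \eqref{formP} with $i=2$, and $Z=X$ otherwise.  In particular, $\varphi(\xi)$ is a nonzero multiple of a given ideal $\fd$ of $M$ with probability $O(1/N\fd)$.

We also need a local estimate.  Let $\ell\leq y$ be a large prime not dividing $m$, and let $\lambda\mid\ell$.  The roots $\beta_{i\sigma}$, regarded as linear forms in $\xi$, are linearly independent modulo $\lambda$.  Therefore
\begin{equation}\label{codim}
\parbox{0.8\textwidth}{$\lambda$ divides the differences of two given distinct pairs of roots, or a given root and a given difference, with probability $O(\ell^{-2})$.  The same bound holds for $\lambda^2$ dividing a given difference.}
\end{equation}

Let $\G_j^0$ be the set of $\xi\in\Lambda$ for which $\varphi(\xi)$ is smooth for all $\varphi\in\Phi_j$.  Let $\G_j\subseteq\G_j^0$ be the subset on which

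(i) every prime power dividing $\Delta_{v^{(j)}}(\xi)$ is at most $y^{C_1}$, and

(ii) the product of the simple primes for $(\xi,v^{(j)})$ exceeds $y$.

\noindent Here $C_1$ is a large constant depending only on $d$.  Both sets are invariant under translation by $v^{(j)}$.  On them, all primes dividing $\Delta_{v^{(j)}}(\xi)$ are at most $y$.

\begin{lemma}\label{trim}
For fixed $j$, the set $\G_j^0\setminus\G_j$ has probability $o(1)$.
\end{lemma}

\begin{proof}
If (i) fails on $\G_j^0$, some $\varphi(\xi)$ is divisible by a prime ideal power of norm greater than $y$.  Smoothness forces its exponent to be at least two, and by \eqref{law} this has probability $o(1)$.

For (ii), let $\varphi\in\Phi_j$ be the form proportional to $\beta_{11}-\beta_{r\sigma_0}$.  By \eqref{law}, $|N\varphi(\xi)|\geq X^{1/2}$ with probability $1-o(1)$.  The logarithm of the part of $N\varphi(\xi)$ composed of primes $\leq y_0$ has mean $O(\log y_0)$, so that part is $x^{o(1)}$ with probability $1-o(1)$.  By \eqref{codim}, the probability that $N\varphi(\xi)$ has a prime factor in $(y_0,y]$ that is not simple is
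\[ \ll\sum_{\ell>y_0}\ell^{-2}+\sum_{\ell\mid m,\ \ell>y_0}\ell^{-1}=o(1). \]
In the same way we may assume that no prime of $K$ over $(y_0,y]$ divides $\varphi(\xi)$ twice.  The product of the simple primes is then at least $X^{1/(3d)}>y$.
\end{proof}

Let $\rho_0\gg1$ be the product of the constants $\rho$ of Section~4 attached to the forms in $\Phi_j$, with $M$ and $Z$ as in \eqref{law}.  It does not depend on $j$.  Put $u_j=1_{\G_j}-\rho_0$.

\begin{lemma}\label{indep}
For fixed $i\neq j$ and a fixed periodic function $\nu$ on $\Lambda$, one has $\Av_\Omega\,\nu u_iu_j=o(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{trim} we may replace $\G_i,\G_j$ by $\G_i^0,\G_j^0$.  Write each indicator of smoothness as $\rho+f$ and expand.  It suffices to show that $\Av_\Omega\,\nu\prod_{\varphi\in\Phi}f\circ\varphi=o(1)$ for every nonempty $\Phi\subseteq\Phi_i\cup\Phi_j$.

In the coordinates $(\xi_1/m,\xi_2)$ the kernels of these forms are fixed subspaces of $K^r$, and we claim that they are distinct.  The kernel of \eqref{formP} is the condition that one coordinate lie in $\delta_jK^\sigma$.  An equality $\delta_iK^\sigma=\delta_jK^\tau$ would put the generator $\delta_i/\delta_j$ in $K^\tau$, and $\delta_jK^\sigma=\delta_jK^\tau$ forces $\sigma=\tau$.  The kernel of \eqref{formL} is the graph of $b\sigma$, where $b=\delta_j/(j\sigma\delta_j)$ has norm $j^{-d}$.  This graph determines $\sigma$ and $j$.  The claim follows.

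Choose $\varphi\in\Phi$ with kernel of least dimension.  For each other $\varphi'\in\Phi$ there is a vector $a'=(ma_1,a_2)$ in $\ker\varphi'\setminus\ker\varphi$, with $a_1,a_2$ fixed (omit $a_2$ if $r=1$).  There is also such a vector outside $\ker\varphi$ that is a period of $\nu$; we list it twice, so that $s\geq2$.  Apply Lemma~\ref{CS} with the progressions $a'[\kappa Y]$, so that $\epsilon\ll\kappa$.  Each $\varphi(a')$ is a fixed nonzero element if $Z=Y$, and $m$ times a fixed nonzero element if $Z=X$.  By \eqref{law} and Proposition~\ref{direc} or~\ref{dilate}, the average is $O(\kappa)+o(1)$.  Let $\kappa\to0$.
\end{proof}

Fix $\eta>0$ and put $z=x^\eta$.  Let $\mathcal R$ be the set of $\xi\in\Omega$ for which $n(\xi)$ has no prime factor less than $z$.  The proportion $\omega(\ell)$ of $\xi\in\Lambda/\ell\Lambda$ with $\ell\mid n(\xi)$ satisfies $1-\omega(\ell)=\prod_{\lambda\mid\ell}(1-1/N\lambda)^r$.  So $V(t)=\prod_{\ell<t}(1-\omega(\ell))\asymp(\log t)^{-r}$.

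\begin{proposition}\label{cover}
For each $\epsilon>0$ there is a fixed $J\geq2$ such that, for large $x$,
\[ |{\mathcal R}\setminus(\G_1\cup\dots\cup\G_J)|\leq\epsilon|\Omega|(\log x)^{-r}. \]
\end{proposition}

\begin{proof}
Let $\nu_t$ be $V(t)^{-1}$ times the indicator that $n(\xi)$ has no prime factor less than $t$.  Fix a small $\eta_1<\eta$, and put $z_1=x^{\eta_1}$ and $J=\lceil\eta_1^{-3}\rceil$.  Let $t$ be large and fixed, and let $i\neq j$ be at most $J$.  In this proof, constants are independent of $\eta_1$, $J$ and $t$ unless indicated.

Apply Lemma~\ref{CS} with $v^{(i)}[T]$ and $v^{(j)}[T]$.  The translation error is a negative power of $x$, while $\nu_{z_1}$ is at most a power of $\log x$.  Hence
\[ |\Av_\Omega(\nu_{z_1}-\nu_t)u_iu_j|\leq\big(\Av_\Omega\bx{\nu_{z_1}-\nu_t}\big)^{1/4}+o(1). \]
Expand the average on the right into sixteen terms.  Each is a sieve problem for $(\xi,h^0,h^1)$ in a box with sides $\gg T$.  All four vertices are sifted by the primes below $t$, and some of them also by the primes in $[t,z_1)$.  By Cauchy-Schwarz the proportion surviving at $\ell$ is at least $(1-\omega(\ell))^4$, so the sieve dimension is uniformly bounded.  The fundamental lemma \cite[Lemma 6.3]{IK}, with level $y$, evaluates each term as a product of local factors times $1+O(e^{-b/\eta_1})$, up to $o(1)$.  Here $b>0$ is a constant.

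If $\ell\nmid n(v^{(i)})n(v^{(j)})$, then $n$ is a nonzero polynomial modulo $\ell$ on every line in either direction.  So $\ell$ divides $n$ at two given vertices with probability $O(\ell^{-2})$, and the normalized local factor is $1+O(\ell^{-2})$.  For the other primes it is $1+O(1/\ell)$.  Those primes divide $m$ or a fixed nonzero integer of size $J^{O(1)}$.  By Proposition~\ref{dilate}(a), the product over $\ell\geq t$ is therefore $1+O_J(t^{-1/2})$, and the product over $\ell<t$ is $O(J)$.  The latter product is the same in all sixteen terms, so the main terms cancel.

Using Lemma~\ref{indep} for $\nu_t$ and letting $t\to\infty$, we get
\[ \limsup_{x\to\infty}|\Av_\Omega\,\nu_{z_1}u_iu_j|\ll(Je^{-b/\eta_1})^{1/4}. \]
Also $\Av_\Omega\,\nu_{z_1}\ll1$.  Outside $\bigcup\G_j$ we have $J^{-1}\sum u_j=-\rho_0$.  So the cardinality in question is at most
\[ \frac{V(z_1)|\Omega|}{\rho_0^2}\,\Av_\Omega\,\nu_{z_1}\Big(\frac1J\sum_ju_j\Big)^2\ll\frac{|\Omega|}{(\eta_1\log x)^r}\Big(\frac1J+(Je^{-b/\eta_1})^{1/4}\Big). \]
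Since $r\leq2$, it suffices to take $\eta_1$ small.
\end{proof}

Define $\tilde E(\xi)=\Psi_{v^{(j)}}(\xi)$, where $j\leq J$ is least with $\xi\in\G_j$.  If there is no such $j$, put $\tilde E(\xi)=0$.

\begin{lemma}\label{approx}
For large $x$, $\sum_{\xi\in{\mathcal R}}|E(\xi)-\tilde E(\xi)|\leq2\epsilon|\Omega|(\log x)^{-r}$.
\end{lemma}

\begin{proof}
For $\xi\in{\mathcal R}\cap\G_j$, a common prime factor of $n(\xi)$ and $\Delta_{v^{(j)}}(\xi)$ lies in $[z,y]$.  By \eqref{codim}, and because $m$ has $O(1)$ prime factors in that range, such a factor occurs with probability $O(1/z)$.  Under a complex embedding, the roots $\beta_{i\sigma}$ and their differences are fixed nonzero linear forms in $(\xi_1/m,\xi_2)$, which ranges over a box of side $\asymp Y$.  So with probability $1-O(Y^{-1/2})$ they all exceed $Y^{1/2}$ in absolute value, and then $R_\xi(0)\ll Y^{-1/2}$.  Now apply Lemma~\ref{recip} and Proposition~\ref{cover}.
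\end{proof}

\begin{proposition}\label{cancel}
There is a fixed $b>0$, depending on $J$, with these properties.

{\rm (a)} Let $r=1$, and let $\mathcal F\subseteq K\otimes\R$ be a fixed bounded region of positive volume with Lipschitz parametrizable boundary.  The mean of $\tilde E$ over the points of $X{\mathcal F}$ in any class of $\Lambda/q\Lambda$ is $O(y_0^{-b})$, uniformly for $q\leq y$.

{\rm (b)} Let $r=2$.  Then $\Av_\Omega\,a_1(\xi_1)a_2(\xi_2)\tilde E(\xi)\ll y_0^{-b}$ for all functions $a_1,a_2$ bounded by~$1$.
\end{proposition}

\begin{proof}
In case (b) put $q=1$.  We have
\[ \tilde E=\sum_{j\leq J}f_j\prod_{i<j}(1-1_{\G_i}),\qquad f_j=\Psi_{v^{(j)}}1_{\G_j}. \]
Fix $j$.  Apply Lemma~\ref{CS} with the progressions $a[T]$, where $a$ runs over the $qv^{(i)}$ with $i\neq j$ and, in case (b), also over $(c_0,0)$ and $(0,c_0)$.  This removes every factor but $f_j$.  Then translate $\xi$ by $kqv^{(j)}$ with $|k|\leq T$.  All translation errors are $O(Y^{-1/2})$.  It remains to bound the mean over $\xi$, $h^0$, $h^1$ of
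\begin{equation}\label{inner}
\Av_{|k|\leq T}\prod_\omega{\mathcal C}^{|\omega|}f_j(\xi^\omega+kqv^{(j)}),
\end{equation}
where the $\xi^\omega$ are the vertices in the definition of $\bx{f_j}(\xi)$.  This vanishes unless all $\xi^\omega\in\G_j$.

Fix $\xi$ and $h^0$, and hence the vertex $\xi^0\in\G_j$.  By (ii) there is a simple prime $\ell\nmid q$ for $\xi^0$, with a corresponding $\lambda$.  Note that $\ell\nmid m$ and $y_0<\ell\leq y$.  For $\omega\neq0$, each difference of roots at $\xi^\omega$ is an affine function of $h^1$.  We claim that it is not identically zero modulo $\lambda$.  For the differences that are units at $\xi^0$, take $h^1=h^0$.  For $\beta_{11}-\beta_{r\sigma_0}$ it is enough that the corresponding form $\varphi\in\Phi_j$ be a $\lambda$-unit at every $a$.  If $r=1$, then
\[ \varphi(qv^{(i)})=q\theta_{\sigma_0}(\delta_i\,\sigma_0\delta_j-\delta_j\,\sigma_0\delta_i), \]
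which is nonzero because $\delta_i/\delta_j$ generates $K$.  If $r=2$, then
\[ \varphi(v^{(i)})=m(j\delta_i\,\sigma_0\delta_j-i\delta_j\,\sigma_0\delta_i), \]
which is nonzero because the two terms have different norms.  The values at $(c_0,0)$ and $(0,c_0)$ are also nonzero.  In every case $\varphi(a)$ is a fixed nonzero number times $1$, $q$ or $m$, which proves the claim.

So for all but a proportion $O(1/\ell)$ of the $h^1$, we have $\ell\nmid\Delta_{v^{(j)}}(\xi^\omega)$ for every $\omega\neq0$.  The product in \eqref{inner} is then $\psi_\ell(\xi^0+kqv^{(j)})$ times functions whose periods are prime to $\ell$.  By \eqref{period} and (i), these periods are at most $y^{C_0C_1}\leq T^{1/6}$, and their product is $x^{O(1)}$.  The functions can therefore be grouped into $O(1)$ functions with periods at most $T^{1/3}$.  By Lemmas~\ref{simple} and~\ref{vdC}, \eqref{inner} is bounded by a fixed negative power of $\ell$.  Since $\ell>y_0$, the proposition follows.
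\end{proof}

\section{Proof of Theorem \ref{digits}}

We prove \eqref{goal}.  Fix a small $\eta>0$, and call an ideal $\fa\neq\OO$ {\it rough\/} if $N\fa$ has no prime factor less than $z=x^\eta$.  Let $d_k(\fa)$ be the number of ordered factorizations of $\fa$ into $k$ rough ideals.  For $N\fa\leq x$ it is $O_\eta(1)$, and it vanishes if $k>1/\eta$.  Taking the logarithm of the Euler product gives Linnik's identity: for rough $\fa$, the sum $\sum_{k\geq1}(-1)^{k-1}d_k(\fa)/k$ equals $1/t$ if $\fa$ is the $t$-th power of a prime, and $0$ otherwise.  Thus
\begin{equation}\label{linnik}
\sum_{N\pp\leq x}\chi(N\pp)E(\pp)=\sum_{k\leq1/\eta}\frac{(-1)^{k-1}}k\,\Sigma_k+O(x^{1/2}),
\end{equation}
where $\Sigma_k=\sum_{N\fa\leq x}d_k(\fa)\chi(N\fa)E(\fa)$.

\begin{lemma}\label{typeII}
For fixed $\eta$ and $k\geq2$, $\Sigma_k=o(x/\log x)$.
\end{lemma}

\begin{proof}
We have $\Sigma_k=\sum_{N\fa\fb\leq x}a_1(\fa)a_2(\fb)E(\fa\fb)$, with bounded coefficients supported on rough ideals.  Fix $\delta>0$ and divide the pairs into boxes $A<N\fa\leq(1+\delta)A$, $B<N\fb\leq(1+\delta)B$.  By the upper bound sieve, a box contains $O_\eta(\delta^2AB/\log^2x)$ rough pairs when $x$ is large.  So the boxes meeting the hyperbola $N\fa\fb=x$ contribute $O_\eta(\delta x/\log x)$, and those with $1/\log x\leq A/B\leq\log x$ contribute $o(x/\log x)$.  The sum of $AB$ over the other boxes is $O_\delta(x\log x)$.  It therefore suffices to show that each of them contributes $o(AB/\log^2x)$ uniformly.  Equivalently, we prove this for an arbitrary choice of one box for each $x$.

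By symmetry assume $A\geq B\log x$.  Restrict $\fa$ and $\fb$ to fixed narrow ideal classes.  Write $\fa=\xi_1\fc_1^{-1}$ and $\fb=\xi_2\fc_2^{-1}$, choosing one totally positive generator for each ideal.  We can do this with $\xi\in\Omega$ for some $X\asymp A^{1/d}$ and $Y\asymp B^{1/d}$.  The sum becomes $\sum_{\xi\in\Omega}a_1(\xi_1)a_2(\xi_2)E(\xi)$, with $a_1a_2$ supported on $\mathcal R$.  By Lemma~\ref{approx} and Proposition~\ref{cancel}(b) it is $O(\epsilon AB/\log^2x)$ for every fixed $\epsilon$ and large $x$.
\end{proof}

\begin{lemma}\label{typeI}
There is $b>0$ such that $\limsup_{x\to\infty}|\Sigma_1|(\log x)/x\ll\eta^{-1}e^{-b/\eta}$, where $b$ and the implied constant are independent of $\eta$.
\end{lemma}

\begin{proof}
The ideals of norm at most $x$ in a narrow class correspond bijectively to the points of a fixed ideal $\fc_1$ in a region $X{\mathcal F}$ of totally positive elements.  Here $X\asymp x^{1/d}$ and $\mathcal F$ is as in Proposition~\ref{cancel}(a), and we may assume these points lie in $\Omega$.  With $r=1$, the parameter $y$ does not depend on $\eta$.  By Lemma~\ref{approx} we may replace $E$ by $\tilde E$, at a cost of $O(\epsilon x/\log x)$.

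Next replace $1_{\mathcal R}(\xi)$ by the upper bound sieve weight $\sum_{q\mid n(\xi)}\lambda_q$ of level $y/D$, where $|\lambda_q|\leq1$ and $q$ is squarefree.  Since $|\tilde E|\leq1$, the fundamental lemma bounds the error by
\[ O\big(e^{-b/\eta}V(z)x\big)+o(x/\log x)\ll\eta^{-1}e^{-b/\eta}x/\log x. \]
For each $q$, split the sum into classes modulo $qD\Lambda$.  On each class $\chi(n(\xi))$ is constant, and a proportion $\prod_{\ell\mid q}\omega(\ell)$ of the classes have $q\mid n(\xi)$.  The sum of these proportions over $q$ is $O(\log x)$.  Since $y_0$ exceeds every power of $\log x$, Proposition~\ref{cancel}(a) shows that the total is $o(x/\log x)$.  Let $\epsilon\to0$.
\end{proof}

Insert Lemmas~\ref{typeII} and~\ref{typeI} in \eqref{linnik} and let $\eta\to0$.  This proves \eqref{goal}, and with it Theorems~\ref{digits} and~\ref{main}.

{\bf Remark.}  The exponent of $G$ enters the proof of \eqref{goal} only through the forms \eqref{formP}.  When $\sigma$ has order two, $\xi\,\sigma\delta-\delta\,\sigma\xi$ fills out a multiple of the field $K^\sigma$, so Section~4 applies.  When $\sigma$ has larger order, its norm is an incomplete norm form, and we do not have the information on smooth values that Lemma~\ref{indep} would require.  Also, Theorem~\ref{digits} controls finitely many digits at a time.  It does not decide whether $F(t)$ is $\pp$-adically bounded at a given prime, which is the question studied in \cite{FHN}.

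\end{document}
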